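\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\per}{\mathrm{per}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Fermi interaction without spatial cutoff]{Spectral theory for the
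Fermi model of the weak interaction: Massless leptons and muon decay without
spatial cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the translation invariant Fermi interaction, with an ultraviolet
cutoff only, between massless leptons and unstable massive leptons. All terms
are kept, including those which create massless particles out of the vacuum.
For small coupling we construct the real-time vacuum correlation functions by a
convergent expansion, uniformly in time. We deduce that the spectrum above the
vacuum is purely absolutely continuous, with a limiting absorption principle
at all energies and $t^{-3}$ local decay, and that the muon obeys the
exponential decay law. If all leptons are massless, the joint energy-momentum
spectrum is absolutely continuous, with analytic densities, in any prescribed
cone strictly inside the light cone once the coupling is small. In particular
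there is no bound state in that cone.
\end{abstract}

\maketitle

\section{Introduction}

In this article we study Fermi's current-current interaction between leptons
in infinite volume. The fields carry an ultraviolet cutoff. There is no spatial
cutoff, no infrared regularization and no counterterm.

Barbaroux and Guillot \cite{BG} expect the Hamiltonian of every model of weak
decays to have absolutely continuous spectrum above its ground state, because
the weak interaction should not bind. They proved this for the decay of the
bosons $W^\pm$, at small coupling and below the electron mass. Their infrared
regularization was removed in \cite{ABFG}. Local decay for a model of the $Z^0$
boson was obtained in \cite{BFG}, and scattering theory was developed in
\cite{AF}. For the Fermi interaction see \cite{AGG,Gu}. In all these works the
interaction is localized in space, so that momentum is not conserved and the
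Hamiltonian acts in Fock space.

Without a spatial cutoff the Fock representation has to be abandoned. The Fermi
interaction creates four massless particles out of the vacuum, everywhere in
space and with arbitrarily small energy. There is no gap to perturb from, and
no evident conjugate operator. Renormalization group methods control such
gapless systems in imaginary time; see \cite{Ma} for the effective electroweak
theory and \cite{GMP} for Weyl semimetals. Imaginary-time bounds can be used
for slowly driven systems \cite{GLMP}, but they do not determine the type of
the spectrum, and they do not distinguish a bound state from a resonance.

Here we show that the renormalization group expansion can be made to converge
in real time, and slightly beyond. This proves the expectation of \cite{BG}, at
all energies, for the translation invariant Fermi model whose leptons are either
massless or unstable. It also gives $t^{-3}$ local decay and the exponential
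decay law of the muon. In a translation invariant theory a bound state is a
mass shell, and not an eigenvalue of the Hamiltonian. We therefore study the
joint spectrum of energy and momentum as well. For massless leptons we exclude
all singular spectrum in the cone $|p|<\kappa E$, for any $\kappa<1$ and small
coupling. To our knowledge, no such spectral result has been published for
interacting fermions in three space dimensions with gapless vacuum polarization.

The method combines two known tools. The first is complex dilation
\cite{AC,BC}, which was coupled with an operator renormalization group for
localized interactions in \cite{BFS}. The second is the convergent multiscale
expansion for fermions \cite{GK,Le}, which we use with the tree formula of
\cite{SW} and the determinant bound of \cite{PS}. A complex dilation respects
momentum conservation and damps the real-time propagator of a massless particle
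at a rate proportional to its momentum. The dilated real-time theory thus has
the power counting of a Euclidean theory. (Compare the complex metrics of
\cite{KS}.) We never construct a dilated Hamiltonian; only correlation
functions are deformed.

Our results have the following limits. The electron is treated as massless,
since stable massive particles are not covered. The bosons $W^\pm$ do not appear
as dynamical fields. We do not describe the joint spectrum near the light cone,
and we do not construct a scattering theory.

Section~\ref{s2} defines the model and Section~\ref{s3} contains the main
results. The expansion is carried out in Sections~\ref{s4} and \ref{s5} and in
the appendix. The spectral conclusions are drawn in Section~\ref{s6}.

\section{The model}\label{s2}

We consider finitely many species $a$ of Dirac fields, with masses $m_a\geq0$.
On $\bigoplus_aL^2(\R^3;\C^4)$ the free Dirac operator is $h=\bigoplus_ah_a$, where
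\[
 h_a(p)=\begin{pmatrix}-\sigma\cdot p&m_a\\ m_a&\sigma\cdot p\end{pmatrix},\qquad
 \omega_a(p)=(p^2+m_a^2)^{\frac12},\qquad
 \Pi_a^\pm=\tfrac12(1\pm h_a/\omega_a).
\]
We write $\hat f(p)=\int\e^{-ip\cdot x}f(x)\,\d x$. Let $\gA$ be the
$C^*$-algebra generated by operators $\psi(f)$, antilinear in $f$, with
$\{\psi(f),\psi^*(f')\}=(f,f')$ and $\{\psi(f),\psi(f')\}=0$. Let $\cG$ be the
space of those $f$ for which $\e^{p^2}\hat f(p)$ is a polynomial. The
$*$-algebra $\cP$ generated by the $\psi(f)$, $f\in\cG$, is dense in $\gA$.

We choose units in which the ultraviolet cutoff is $1$. Let $\phi_a(x)$ consist
of the two upper, i.e.\ left-handed, components of $(\e^{\Delta}\psi_a)(x)$.
These are bounded operators, and $\phi_a(0)\in\cP$. The formal Hamiltonian is
\begin{equation}\label{formal}
 H_0+g\int_{\R^3}v(x)\,\d x,\qquad g\in\R,
\end{equation}
where $H_0$ is the free Dirac Hamiltonian and $v$ is as follows.

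\begin{hypothesis}\label{h1}
$v(x)$ is a self-adjoint linear combination, with constant coefficients, of
totally antisymmetrized products of two components of $\phi^*(x)$ and two
components of $\phi(x)$. It is invariant under

\noindent$(i)$ the spin rotations $\phi_a\mapsto u\phi_a$, $u\in SU(2)$;

\noindent$(ii)$ the CP substitution $\phi_a\mapsto\sigma_2\phi_a^*$;

\noindent$(iii)$ a group of phase changes $\phi_a\mapsto\e^{i\theta_a}\phi_a$
which contains, for each $a\neq a'$, an element with
$\e^{i\theta_a}\neq\e^{i\theta_{a'}}$.
\end{hypothesis}

\begin{remark}\label{VA}
The main example is the $V-A$ interaction, with $g$ the Fermi constant. Here $v$
is the antisymmetrization of
\[
 2\sqrt2\,\Big(J_0^*J_0-\sum_{r=1}^3J_r^*J_r\Big),\qquad
 J_r=\sum_{l=e,\mu,\tau}\phi_{\nu_l}^*\sigma_r\phi_l,\qquad \sigma_0=1 .
\]
The group in $(iii)$ is generated by the electric charge and the lepton numbers.
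\end{remark}

We give a meaning to \eqref{formal} by a limit of finite volumes. For a Schwartz
function $f$ let $f^L$ be the restriction to $\Lambda_L=(-L/2,L/2]^3$ of
$\sum_{n\in\Z^3}(-1)^{n_1+n_2+n_3}f(\cdot+nL)$. If $A$ is a sum of
antisymmetrized products of fields, $A^L$ is obtained by replacing each $f$ by
$f^L$. Then $\|A^L-A\|\to0$. Let
\[
 H_L=H_{0,L}+g\int_{\Lambda_L}v(x)^L\,\d x ,
\]
where $H_{0,L}\geq0$ is the free Dirac Hamiltonian in $\Lambda_L$ with
antiperiodic boundary conditions. The perturbation is bounded. Let
$\la\cdot\ra_{T,L}$ be the state with density matrix proportional to
$\e^{-TH_L}$, extended in any way to a state of $\gA$. Let $\alpha^L_t$ be the
dynamics of $H_L$, acting trivially on the fields outside $\Lambda_L$.

\begin{proposition}\label{dyn}
Suppose that Hypothesis~\ref{h1} holds. Then $\alpha^L_t$ converges strongly to
a strongly continuous group which commutes with translations. Denote the
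resulting action of $\R\times\R^3$ by $\alpha_{t,x}$. For every $\delta>0$ there
is $g_1(\delta)>0$ such that, for $|g|\leq g_1(\delta)$ and $A,B\in\cP$ of
definite parity, the graded commutator satisfies
\begin{equation}\label{LR}
 \|[\alpha_{t,x}(A),B]_\mp\|\leq C_{A,B,\delta}\,\e^{(1+\delta)|t|-|x|}.
\end{equation}
\end{proposition}

\begin{proof}
This is a Lieb--Robinson argument; see \cite{GNRS} for a related model. The free
Dirac equation has propagation speed $1$, so that
$\|\e^{r|x|}\e^{ith}f\|\leq\e^{r|t|}\|\e^{r|x|}f\|$ for $r>0$. With $r=1+\delta/2$
the Cauchy--Schwarz inequality gives
\begin{equation}\label{free}
 \int\e^{|y|}\,|(\e^{ith}\e^\Delta f)(y)|\,\d y\leq C_{f,\delta}\,\e^{r|t|},
 \qquad f\in\cG .
\end{equation}
Let $\mathsf j(x)=\partial v(x)/\partial\phi^*(x)$. This is an antisymmetrized
cubic polynomial, which we regard as a spinor with vanishing right-handed
components. Duhamel's formula reads
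\begin{equation}\label{duhamel}
 \alpha_t^L(\psi(f)^L)=\psi(\e^{ith}f)^L-ig\int_0^t\!\d s\int_{\R^3}\!\d y\;
 \overline{(\e^{i(t-s)h}\e^\Delta f)(y)}\cdot\alpha^L_s(\mathsf j(y)^L).
\end{equation}
For $\psi(f)=\phi(x)$ it is a closed equation for $\alpha^L_t(\phi(x)^L)$. These
operators are uniformly bounded, so the cubic term is Lipschitz. Gronwall's
lemma, applied to
$\sup_x\e^{-|x|}\|\alpha^L_t(\phi(x)^L)-\alpha^{L'}_t(\phi(x)^{L'})\|$, shows that
they converge, locally uniformly in $t$. By \eqref{duhamel} so does
$\alpha^L_t(\psi(f))$. The limiting equation has a unique bounded solution, which
gives translation covariance.

Now anticommute the limiting equation with $\psi(f')$ or $\psi^*(f')$,
$f'\in\cG$. The free term is $O(\e^{|t|-|x|})$. Iterating with \eqref{free}, we
bound the anticommutator with $\alpha_t(\phi(x))$ by
$C\e^{(r+C_\delta|g|)|t|-|x|}$. One more use of \eqref{duhamel}, and the Leibniz
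rule, give \eqref{LR}.
\end{proof}

\section{Main results}\label{s3}

We shall assume that every massive lepton decays according to Fermi's golden
rule. Let $m_a>0$, and let $\mathsf j_a$ be the component of $\mathsf j(0)$ along
a unit spinor in the range of $\Pi_a^+(0)$. Let $\Omega_0$ be the free Fock
vacuum. Then $\mathsf j_a^*\Omega_0$ and $\mathsf j_a\Omega_0$ are three-particle
vectors; self-contractions vanish by symmetry. Call their wave functions
$u_+$ and $u_-$, and define the finite positive measure
\[
 \gm_a(\d E)=(2\pi)^3\sum_\pm\int|u_\pm|^2\,\delta(p_1+p_2+p_3)\,
 \delta\Big(E\mp\sum_{r=1}^3\omega(p_r)\Big)\d p_1\d p_2\d p_3\,\d E .
\]
A sum over the species and spins of the three particles is understood.

\begin{hypothesis}\label{h2}
For each $a$ with $m_a>0$, the measure $\gm_a$ dominates a positive multiple of
Lebesgue measure near $E=m_a$.
\end{hypothesis}

Lemma~\ref{second} below shows that the limit
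\begin{equation}\label{za}
 z_a=\lim_{\theta\downarrow0}\int\frac{\gm_a(\d E)}{m_a\e^{i\theta}-E}
\end{equation}
exists. By Hypothesis~\ref{h2}, $\Gamma_a=-2\Im z_a>0$.

\begin{remark}
Hypothesis~\ref{h2} is empty if all masses vanish. It holds for the interaction
of Remark~\ref{VA} with massless electron and neutrinos and arbitrary
$m_\mu,m_\tau>0$. Indeed, by scaling, the channel $l\to\nu_l\,e\,\bar\nu_e$
contributes to $\gm_l$ a density equal to $E^5$ times a continuous positive
function of $E>0$. The number $g^2\Gamma_\mu$ is the usual lowest order decay
rate of the muon, computed with the cutoff.
\end{remark}

Our first result provides the vacuum. Its proof uses only the Euclidean part of
the expansion, which is close to \cite{Ma,GMP}.

\begin{theorem}\label{t1}
Suppose that Hypothesis~\ref{h1} holds. There is $g_2>0$ such that, for
$|g|<g_2$, the states $\la\cdot\ra_{T,L}$ converge as $\min(T,L)\to\infty$ to a
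translation invariant ground state $\la\cdot\ra$ of the dynamics. For
$A\in\cP$, $\la A\ra$ is the sum of a convergent power series in $g$.
\end{theorem}

From now on we work in the GNS representation of this state. We denote the
vacuum vector by $\Omega$ and the projection onto $\Omega^\perp$ by $P_\perp$. The
Hamiltonian $H\geq0$ and the momentum $P$ are defined by
$\e^{itH-ix\cdot P}A\Omega=\alpha_{t,x}(A)\Omega$.

\begin{theorem}\label{t2}
Suppose that Hypotheses~\ref{h1} and \ref{h2} hold. There are $g_3,c>0$ such that
the following holds for $0<|g|\leq g_3$, with $\vartheta=cg^2$.

\noindent$(i)$ Zero is a simple eigenvalue of $H$. On $\Omega^\perp$ the spectrum
of $H$ is purely absolutely continuous and equal to $[0,\infty)$.

\noindent$(ii)$ Limiting absorption principle. For $A,B\in\cP$ the function
$(A\Omega,P_\perp(H-z)^{-1}B\Omega)$ extends from $\Im z>0$ to a bounded
holomorphic function on the sector $-\vartheta<\arg z<\pi$.

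\noindent$(iii)$ Local decay. For $A,B\in\cP$ and $t\in\R$,
\[
 |(A\Omega,P_\perp\e^{-itH}B\Omega)|\leq C_{A,B,g}\,(1+|t|)^{-3}.
\]
\end{theorem}

The rate $t^{-3}$ is that of the free massless field. The next theorem concerns
bound states.

\begin{theorem}\label{t3}
Suppose that Hypothesis~\ref{h1} holds.

\noindent$(i)$ Let all masses vanish and let $0<\kappa<1$. There is $g_\kappa>0$
such that, for $|g|\leq g_\kappa$, the joint spectral measure of $(H,P)$ is
absolutely continuous with respect to Lebesgue measure on the cone
\[
 \{(E,p)\in\R^4;\ |p|<\kappa E\}.
\]
For $A\in\cP$, the spectral density of $A\Omega$ is real analytic in this cone.

\noindent$(ii)$ For general masses, under the assumptions of Theorem~\ref{t2},
the same conclusions hold with $\kappa=\vartheta$.
\end{theorem}

In particular no mass shell carries spectral weight in these cones. The free
mass shell of the muon is replaced by a resonance:

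\begin{theorem}\label{t4}
Suppose that Hypotheses~\ref{h1} and \ref{h2} hold. Let $m_a>0$ and let $f\in\cG$
belong to the species $a$. Then
\[
 \lim_{g\to0}\ \sup_{t>0}\ (1+t)^{\frac32}
 \Big|\big(\psi^*(f)\Omega,\e^{-itH}\psi^*(f)\Omega\big)
 -\e^{-ig^2z_at}\big(f,\e^{-it\omega_a}\Pi_a^+f\big)\Big|=0 .
\]
\end{theorem}

If $\Pi^+_a(0)\hat f(0)\neq0$, the free amplitude is of exact order $t^{-3/2}$, by
stationary phase. The ratio of the interacting survival probability to the free
one is then $\e^{-g^2\Gamma_at}+o(1)$, uniformly for $t\geq t_0(f)$.

We now introduce the main ingredient of the proofs. For $A,B\in\cP$ and
$\Re\tau\geq0$ set
\[
 F_{A,B}(\tau,x)=(A^*\Omega,P_\perp\e^{-\tau H+ix\cdot P}B\Omega).
\]
We shall put $\tau=\zeta s$ and $x=y/\lambda$, with $\zeta$ and $\lambda$ complex.
Real time corresponds to $\zeta=i$. Let $\lambda_0=\e^{-i/20}$,
$\mathcal C=\{\e^{i\theta};\,0\leq\theta\leq\pi/2\}$ and, for $0<\epsilon<1/10$,
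\begin{align*}
 \cU_1&=\{(\zeta,\lambda);\ |\lambda-1|<\tfrac1{10},\ \tfrac12<|\zeta|<2,\
   |\arg\zeta|<\tfrac{2\pi}5\},\\
 \cU_2&=\{(\zeta,\lambda_0);\ \operatorname{dist}(\zeta,\mathcal C)<3\vartheta\},\\
 \cU_3(\epsilon)&=\{(\zeta,\lambda);\ |\lambda-1|<\tfrac1{10},\
   \tfrac12<|\zeta|<2,\ |\arg(\zeta\lambda)|<\tfrac\pi2-\epsilon\}\supset\cU_1 .
\end{align*}

\begin{proposition}\label{main}
Under the hypotheses of Theorem~\ref{t2}, let $\cU=\cU_1\cup\cU_2$, with $c$ and
$g\neq0$ small enough. If all masses vanish, we may instead take
$\cU=\cU_3(\epsilon)$, with $g$ small depending on $\epsilon$. For $A,B\in\cP$
there is a function $\Phi(\zeta,\lambda;s,y)$ on $\cU\times(0,\infty)\times\R^3$,
measurable in $(s,y)$ and holomorphic in $(\zeta,\lambda)$ (in $\zeta$ on
$\cU_2$), such that
\begin{align}
 |\Phi(\zeta,\lambda;s,y)|&\leq C_{A,B,g}\,(1+s+|y|)^{-3}
   &&\text{on }\cU,\label{bound}\\
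 \Phi(\zeta,\lambda;s,y)&=F_{A,B}(\zeta s,y/\lambda)
   &&\text{on }\cU_1\cap\{\lambda\in\R\}.\label{ident}
\end{align}
\end{proposition}

\section{Existence of the ground state and proof of
Proposition~\ref{main}}\label{s4}

We write $\xi=(s,y)$ and $k=(k_0,p)$. A kernel $C(\xi)$ is identified with its
symbol $\int\e^{ik_0s-ip\cdot y}C(\xi)\,\d\xi$. Constants implied by $\lesssim$
are independent of $g,\zeta,\lambda,T,L$ and of the integers $j,J$ introduced
below.

\subsection{The perturbation series}
Let $\Psi,\bar\Psi$ be Grassmann fields on $\R^4$, and let
\[
 D(k)=\e^{p^2/4}\big(-ik_0+\zeta h(\lambda p)\big),\qquad
 \hat f_\lambda(p)=\lambda^{3/2}\e^{p^2/8}\hat f(\lambda p)\quad(f\in\cG).
\]
Write $A\in\cP$ as a sum of antisymmetrized products. For real $\lambda$, define
$A_0$ by the substitutions
\[
 \psi(f)\to\int\overline{f_\lambda(y)}\cdot\Psi(0,y)\,\d y,\qquad
 \psi^*(f)\to\int\bar\Psi(0,y)\cdot f_\lambda(y)\,\d y .
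\]
The coefficients are Schwartz functions and extend holomorphically to
$|\lambda-1|<1/10$. Put $U=-\zeta g\lambda^{-3}v(0)_0$.

For finite $T,L$ the fields are antiperiodic with respect to the generators of
the lattice $\mathbb L=T\Z\times L\Z^3$, and $C^\per$ is the antiperiodization of
$C$. For $T=L=\infty$ we set $C^\per=C$. Let $\E_C$ be the Gaussian expectation
with $\E_C(\Psi(\xi)\bar\Psi(\xi'))=C^\per(\xi-\xi')$. Let $W^{[\xi]}$ be the
translate of $W$ by $\xi$, and $I(W)=\int_{\R^4/\mathbb L}W^{[\xi]}\d\xi$.

Let $\zeta,\lambda$ be real, $L'=L/\lambda$ and $0<s<T$. Dyson's expansion and
Wick's theorem give, after the change of variables $\tau=\zeta s$, $x=y/\lambda$,
\begin{equation}\label{dyson}
 \big\la\e^{\zeta sH_{L'}}\alpha_{0,y/\lambda}(A)^{L'}\e^{-\zeta sH_{L'}}B^{L'}
 \big\ra_{\zeta T,L'}
 =\frac{\E_{D^{-1}}\big(A_0^{[\xi]}B_0\,\e^{I(U)}\big)}{\E_{D^{-1}}\big(\e^{I(U)}\big)}
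\end{equation}
as formal power series in $g$. Here $(D^{-1})^\per$ is the Fourier series with
coefficients $D(k)^{-1}$. Since products are antisymmetrized, a kernel with a jump
at $s=0$ takes the mean of its two limits there.

Call a symbol \emph{symmetric} if it is diagonal in the species, covariant under
the rotations of the cube, and satisfies $C(k_0,p)=-\Theta\,C(-k_0,p)^t\,\Theta$
with $\Theta=\operatorname{diag}(\sigma_2,-\sigma_2)$. This expresses invariance
under the transformations of Hypothesis~\ref{h1} that preserve the box. The symbol
$D$ is symmetric. A $2\times2$ matrix commuting with the spin rotations of the
cube is a scalar, and the last condition reverses the sign of a scalar. Hence:
\begin{enumerate}
\item[(S1)] for a symmetric covariance, all self-contractions of $U$ vanish;
\item[(S2)] a continuous symmetric symbol which has only left-handed components
vanishes at $k=0$.
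\end{enumerate}

\subsection{One integration step}
A \emph{vertex} is a series $W=\sum_{n\geq0}\int W_n(\d\xi_1\cdots\d\xi_n)
\Psi^\sharp(\xi_1)\cdots\Psi^\sharp(\xi_n)$, where the $W_n$ are antisymmetric
complex measures on $\R^{4n}$ and the indices of the fields are summed. Set
\[
 w_\ell(\xi)=(1+|\xi|/\ell)^5,\qquad
 \|W\|_{\rho,\ell}=\sum_n\rho^n\int\max_rw_\ell(\xi_r)\,\d|W_n| .
\]
The norm without the weight is $\|W\|_\rho$. A kernel $C$ is
\emph{$(\rho,\ell,b)$-admissible} if
\begin{equation}\label{adm}
\begin{gathered}
 \sup w_\ell|C|\leq\rho^2,\qquad\int w_\ell|C|\,\d\xi\leq b\ell,\\
 \Big|\det\big((u_r,u'_{r'})\,C^\per_{i_ri'_{r'}}(\xi_r-\xi'_{r'})\big)_{r,r'\leq n}\Big|
 \leq(\rho/4)^{2n}
\end{gathered}
\end{equation}
for all $n$, all points and indices, and all unit vectors $u_r,u'_r$ in a Hilbert
space. We write $\E^T_C$ for truncated expectations of functions of $\Psi+\Psi'$
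with respect to $\Psi'$.

\begin{lemma}\label{tree}
Let $C$ be $(\rho,\ell,b)$-admissible, let $R$ be an even vertex, and let
$\varepsilon=2^{12}b\ell\rho^{-2}\|R\|_{\rho,\ell}$. For $n\geq0$ there are vertices
$\cE_n(W;R)$ and $\cE^\xi_n(W,W';R)$, linear in $W$ and $W'$, with the following
properties.

\noindent$(i)$ For finite $T,L$, with $n$ copies of $I(R)$ and the sign $+$ for
$\mathbf n=0$,
\begin{align*}
 \E^T_C(W;I(R);\dots;I(R))&=\cE_n(W;R),\\
 \E^T_C(W^{[\xi]};W';I(R);\dots;I(R))&=\sum_{\mathbf n\in\mathbb L}\pm\,
 \cE^{\xi+\mathbf n}_n(W,W';R).
\end{align*}
Constant terms of $W$ and $W'$ contribute only to $\cE_0(W;R)$.

\noindent$(ii)$ For finite or infinite $T,L$,
\begin{align*}
 \|\cE_n(W;R)\|_{\rho/2,\ell}&\leq n!\,\varepsilon^n\|W\|_{\rho,\ell},\qquad
 \|\cE_n(W;R)\|_{\rho/2}\leq n!\,\varepsilon^n\|W\|_{\rho},\\
 \|\cE^\xi_n(W,W';R)\|_{\rho/2}&\leq2^7(n+1)!\,\varepsilon^n\,w_\ell(\xi)^{-1}
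 \|W\|_{\rho,\ell}\|W'\|_{\rho,\ell}.
\end{align*}

\noindent$(iii)$ The construction respects the symmetries above and holomorphic
dependence on parameters. The vertices converge in norm if $W,W',R$ do, $C$
converges in the two norms in \eqref{adm}, and $C^\per$ converges pointwise.
\end{lemma}

Lemma~\ref{tree} is proved in the appendix.

\subsection{The recursion}
Let $\ell_j=2^{20j}$. Let $J\geq1$ be the least integer with $\ell_J\geq g^{-2}$;
if all masses vanish, take $J=0$. Thus $\ell_J$ is of the order of the lifetimes.
Fix an even $\chi\in C_0^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. Put
$\chi_0=1$ and define $\chi_j$, $j\geq1$, on a species of mass $m$ by
\[
 \chi_j(k)=\begin{cases}
 \chi(\ell_j|k|)&\text{if }m=0,\\
 \sum_\pm\chi\big(\ell_j(k_0\mp m)/m\big)\,\chi\big(\ell_j^{1/2}|p|/m\big)
   &\text{if }m>0,\ j\leq J,\\
 0&\text{if }m>0,\ j>J.
 \end{cases}
\]
Then $\chi_j=1$ on the support of $\chi_{j+1}$. We also set
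\[
 \gamma_j^2=\ell_j^{-3/2}\min(1,\ell_J/\ell_j)^{3/2},\qquad\text{so that}\quad
 \gamma_{j+1}\leq2^{-15}\gamma_j .
\]

Start from $R_0=U$, $Q_0=0$, $X^\xi_0=0$ and the vertices $A_0,B_0$. With
$\Sigma_j=\sum_{i\leq j}Q_i$, the covariance of step $j$ is
\begin{equation}\label{Cj}
 C_j=(\chi_j-\chi_{j+1})\,(D-\Sigma_{j-1}-\chi_jQ_j)^{-1}.
\end{equation}
Using this covariance in Lemma~\ref{tree}, define
\begin{equation}\label{rec}
\begin{gathered}
 W_{j+1}=\sum_n\frac{\cE_n(R_j;R_j)}{(n+1)!},\qquad
 A_{j+1}=\sum_n\frac{\cE_n(A_j;R_j)}{n!},\\
 X^\xi_{j+1}=\sum_n\frac{\cE_n(X_j^\xi;R_j)}{n!}+Y_j^\xi,\qquad
 Y_j^\xi=\sum_n\frac{\cE^\xi_n(A_j,B_j;R_j)}{n!},
\end{gathered}
\end{equation}
and $B_{j+1}$ like $A_{j+1}$. Let $R_{j+1}$ be the part of $W_{j+1}$ of degree at
least $4$. The quadratic part of $W_{j+1}$, integrated over translations, has the
form $\int\bar\Psi\,Q_{j+1}*\Psi$, and this defines the measure $Q_{j+1}$. By
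induction, $C_j$ and $Q_j$ are symmetric and $Q_j$ has only left-handed
components. We write $\|Q\|_j=\int w_{\ell_j}\,\d|Q|$; this norm is
submultiplicative.

We consider two settings.
\begin{enumerate}
\item[(a)] $(\zeta,\lambda)\in\cU_1$, $g$ is complex, $J$ is fixed arbitrarily, and
$\ell_j\leq\min(T,L)\leq\infty$. Hypothesis~\ref{h2} is not needed.
\item[(b)] $(\zeta,\lambda)\in\cU_2$ or $\cU_3(\epsilon)$ as in
Proposition~\ref{main}, $g$ is real, and $T=L=\infty$.
\end{enumerate}

\begin{lemma}\label{cov}
There is $b>0$ such that the following holds in both settings, for every $q>0$
and all $g$ small enough depending on $q$. If the recursion is defined up to $Q_j$
and
\begin{equation}\label{Q}
 \|Q_i\|_i\leq q|g|^2\ell_i^{-5/4}\qquad(i\leq j),
\end{equation}
then $C_j$ is well defined and $(b\gamma_j,\ell_j,b)$-admissible.
\end{lemma}

This lemma is proved in Section~\ref{s5}. We now use it to control \eqref{rec}.
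Let $\rho_j=b\gamma_j$ and
\[
 \varepsilon_j=2^{12}b\ell_j\rho_j^{-2}\|R_j\|_{\rho_j,\ell_j},\qquad
 \varepsilon'_j=2^{12}b\ell_j\rho_j^{-2}\|R_j-U\|_{\rho_j,\ell_j}.
\]
Since $U$ is quartic, $\varepsilon_j\leq c_1|g|\ell_j^{-1/2}+\varepsilon'_j$ for a
constant $c_1$. We claim that, for small $g$ with $4c_1|g|\leq1$, \eqref{Q} holds
and
\begin{equation}\label{eps}
 \varepsilon'_j\leq4c_1^2|g|^2\ell_j^{-1/4},\qquad\text{hence}\qquad
 \varepsilon_j\leq2c_1|g|\ell_j^{-1/4}\leq\tfrac12 .
\end{equation}
This is clear for $j=0$. Assume it up to $j$. By (S1), $\cE_0(U;R_j)=U$. So
Lemmas~\ref{cov} and \ref{tree} give
\[
 2^{12}b\ell_j\rho_j^{-2}\|W_{j+1}-U\|_{\rho_j/2,\ell_j}
 \leq\varepsilon_j'+\varepsilon_j^2\leq8c_1^2|g|^2\ell_j^{-1/4}.
\]
The quadratic part of this inequality is \eqref{Q} for $i=j+1$, with a constant $q$
depending only on $b$ and $c_1$. For the part of degree at least $4$, passing to
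the normalization of step $j+1$ gains the factor
\[
 \frac{\ell_{j+1}}{\ell_j}\Big(\frac{\rho_j}{\rho_{j+1}}\Big)^2
 \Big(\frac{2\rho_{j+1}}{\rho_j}\Big)^4\leq2^{20}\cdot2^4\cdot2^{-30}=\frac1{64}.
\]
As $\ell_{j+1}^{-1/4}=\ell_j^{-1/4}/32$, this proves \eqref{eps} for $j+1$.

Next let $\rho_ja_j$ and $\rho_ja'_j$ be the norms $\|\cdot\|_{\rho_j,\ell_j}$ of the
parts of $A_j$ of degree $1$ and of degree at least $2$. Put
$e_j=a_j'+2\varepsilon_j(a_j+a'_j)$. The vertex $A_{j+1}$ differs from the part of
$A_j$ of degree at most $1$ by at most $\rho_je_j$ in the norm
$\|\cdot\|_{\rho_j/2,\ell_j}$. Therefore
\[
 a_{j+1}\leq a_j+2e_j,\qquad a'_{j+1}\leq2^{-13}e_j .
\]
Since $\sum\varepsilon_j\lesssim|g|$, we obtain $\sum e_j\lesssim a_0'+|g|a_0$. Denote
the constant term of a vertex by $[W]$. It follows that $[A_j]$ converges, and that
\begin{equation}\label{obs}
\begin{aligned}
 \|A_j-[A_j]\|_{\rho_j,\ell_j}&\lesssim\rho_j,\\
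 \|A_j-[A_j]-A_0\|_{\rho_j,\ell_j}&\lesssim|g|\rho_j\quad\text{if $A_0$ is linear.}
\end{aligned}
\end{equation}
The same holds for $B_j$. Hence
$\|Y_i^\xi\|_{\rho_i/2}\lesssim\gamma_i^2/w_{\ell_i}(\xi)$.

Now $X_j^\xi$ is the sum of the $Y_i^\xi$, $i<j$, transported by the later linear
steps of \eqref{rec}. Step $j$ fixes constants. It maps a vertex $W$ without
constant term to one whose norm $\|\cdot\|_{\rho_j/2}$ is at most
$2\|W\|_{\rho_j}\leq2^{-13}\|W\|_{\rho_{j-1}/2}$. So $[X_j^\xi]$ converges, uniformly
in the parameters, and
\begin{equation}\label{X}
 |[X^\xi_j]|\lesssim\sum_{i<j}\frac{\gamma_i^2}{w_{\ell_i}(\xi)}
 \lesssim\ell_J^{3/2}(1+|\xi|)^{-3}.
\end{equation}
For $T=L=\infty$ we define $\Phi(\zeta,\lambda;\xi)=\lim_j[X_j^\xi]$. The recursion is
the same on all the sets $\cU_r$, and all its series converge uniformly. Thus $\Phi$
is holomorphic and satisfies \eqref{bound}.

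\subsection{The infinite volume limit}
Let $(\zeta,\lambda)\in\cU_1$ be real, fix $J$, and let $T,L\geq\ell_J$ be finite.
Let $j_*$ be the first index with $\ell_{j_*}>\min(T,L)$.

We first check that \eqref{rec} computes \eqref{dyson} as a formal power series.
After $j$ steps the remaining covariance is $\chi_j(D-\Sigma_{j-1})^{-1}$. Absorbing
$Q_j$ into the Gaussian expectation changes it to
\[
 \chi_j(D-\Sigma_{j-1}-\chi_jQ_j)^{-1}=C_j+\chi_{j+1}(D-\Sigma_j)^{-1}.
\]
By Lemma~\ref{tree}$(i)$, \eqref{rec} is then the cumulant expansion for the
integration over the field with covariance $C_j$. The antiperiodic momenta satisfy
$|k|\geq\pi/\min(T,L)$, so $\chi_{j_*}$ vanishes on them and nothing remains to be
integrated after $j_*$ steps. Therefore $\la A^{L'}\ra_{\zeta T,L'}=[A_{j_*}]$, and the
left side of \eqref{dyson} equals
\begin{equation}\label{finite}
 [A_{j_*}][B_{j_*}]+\sum_{\mathbf n\in\mathbb L}\pm[X_{j_*}^{\xi+\mathbf n}].
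\end{equation}
These expressions are holomorphic in a disc $|g|<g_2$ independent of $T,L,J$. The
Gibbs expectations are quotients of entire functions of $g$, with denominators that
do not vanish for real $g$. The identities therefore hold numerically for real
$|g|<g_2$.

Let $\min(T,L)\to\infty$ with $\xi$ fixed. By the first inequality in \eqref{X}, the
terms $\mathbf n\neq0$ in \eqref{finite} are bounded by a multiple of
$\sum_{i<j_*}\gamma_i^2(\ell_i/\min(T,L))^5$, which tends to $0$. For each fixed $j$,
the vertices and $C_j$ converge to their values for $T=L=\infty$. This follows by
induction from Lemma~\ref{tree}$(iii)$ and the series \eqref{neumann} below. The
convergence in $j$ is uniform in $T,L$. Hence $[A_{j_*}]$ has a limit, holomorphic in
$g$, and the sum in \eqref{finite} tends to $\Phi(\zeta,\lambda;\xi)$.

Taking $\zeta=\lambda=1$, we see that $\la\cdot\ra_{T,L}$ converges on $\cP$, hence on
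$\gA$. By Proposition~\ref{dyn} the limit is invariant under $\alpha_{t,x}$. By the KMS
condition, the functions
\[
 \tau\mapsto\la\e^{\tau H_L}\alpha_{0,x}(A)^L\e^{-\tau H_L}B^L\ra_{T,L}
\]
are holomorphic and uniformly bounded on $0<\Re\tau<T$. At $\tau=it$ they converge to
$\la\alpha_{t,x}(A)B\ra$. By the Poisson formula for the strip, they converge on
$\Re\tau>0$ to a bounded holomorphic function with these boundary values. Thus
$H\geq0$, and the limit is $F_{A,B}(\tau,x)+\la A\ra\la B\ra$. This proves
Theorem~\ref{t1}. It also proves \eqref{ident} for real $\zeta$, and therefore on
$\cU_1\cap\{\lambda\in\R\}$. The proof of Proposition~\ref{main} is complete. \qed

\section{Proof of Lemma~\ref{cov}}\label{s5}

We treat one species at a time and drop the index $a$. The eigenvalues of
$\e^{-p^2/4}D(k)$ are $-ik_0\pm\zeta\omega(\lambda p)$, where
$\omega(\lambda p)=(m^2+\lambda^2p^2)^{1/2}$. If $m=0$, then
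$\omega(\lambda p)=\lambda|p|$ and $\Re(\zeta\lambda)\gtrsim1$, so both eigenvalues have
modulus $\gtrsim|k|$. If $m>0$ and $(\zeta,\lambda)\in\cU_1$, they have modulus
$\gtrsim1+|k|$. If $m>0$ and $\lambda=\lambda_0$, then $-\arg\omega(\lambda p)$ lies
between a positive multiple of $\min(p^2,1)$ and $1/20$. Hence
\begin{equation}\label{damp}
 \Re\big(\zeta\omega(\lambda_0p)\big)\gtrsim|\zeta-i|+\min(p^2,|p|),
 \qquad\zeta\in\mathcal C .
\end{equation}
On $\mathcal C$, the matrix $D$ is thus singular only for $\zeta=i$ and $k=(\pm m,0)$.

Say that $C$ has determinant constant $\gamma$ if the determinants in \eqref{adm} are
bounded by $\gamma^{2n}$. By Laplace's expansion, determinant constants add when kernels
are added. By Gram's inequality, $\gamma^2$ may be taken to be a multiple of the $L^1$
norm of the symbol, or of the corresponding Riemann sum if $T,L<\infty$.

\subsection{The first step}
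On the support of $1-\chi_1$ both eigenvalues have modulus $\gtrsim1+|k|$, for small
$g$. So the symbol $C_0(k)-\e^{-p^2/4}ik_0/(1+k_0^2)$ and all its derivatives are
$O(\e^{-p^2/8}(1+k_0^2)^{-1})$. Its kernel decreases rapidly and has a bounded
determinant constant.

The subtracted term is a Gaussian in $y$ times $\frac12\operatorname{sgn}(s)\e^{-|s|}$.
For $s,s'\in[0,T)$, the antiperiodization of $1_{s>s'}\e^{-(s-s')}$ is
\[
 1_{s>s'}\e^{-(s-s')}-\e^{-s}\e^{-(T-s')}/(1+\e^{-T}).
\]
Gram's inequality applies to the second term. For the first we argue as in \cite{PS}.
Absorb the spatial factor into vectors $u_r,u'_r$ of bounded norm. The determinant is
then, up to sign, the Fock vacuum expectation of a time-ordered product of fermionic
operators $a(u_r)$, $a^*(u'_r)$, separated by contractions $\e^{-tN}$. Here $N$ is the
number operator, and creation operators stand to the left at equal times. The
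determinant is therefore at most $\prod\|u_r\|\|u'_r\|$. The part $s<s'$ is obtained by
transposition. This settles the case $j=0$.

\subsection{Reduction to a Neumann series}
Let $j\geq1$, and $j\leq J$ if $m>0$. Define $\tilde\chi_j$ like $\chi_j-\chi_{j+1}$, with
$\chi(\cdot)$ replaced by $\chi(\cdot/2)$ in the first term and by $\chi(2\,\cdot)$ in the
second. Then $\tilde\chi_j=1$ on the support of $\chi_j-\chi_{j+1}$. Given a reference
symbol $D_*$, put
\[
 S=\tilde\chi_jD_*^{-1},\qquad K=\tilde\chi_j(D_*-D+\Sigma_{j-1}+\chi_jQ_j).
\]
Whenever the series converges,
\begin{equation}\label{neumann}
 C_j=(\chi_j-\chi_{j+1})\sum_{n\geq0}(SK)^nS .
\end{equation}
We shall show that
\begin{equation}\label{goal}
 \|S\|_j\lesssim\ell_j,\qquad\sum_{n\geq1}\|(SK)^nS\|_j=o(1)\,\ell_j\quad(g\to0),
\end{equation}
uniformly in $j$ and in the parameters. The first constant is independent of $q$.

This suffices. Indeed, the support of $\chi_j$ has volume $\lesssim\ell_j^{-4}$ if $m=0$ and
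$\lesssim\ell_j^{-5/2}$ if $m>0$. In both cases the volume is $\lesssim\gamma_j^2/\ell_j$.
The same bound holds for its Riemann sum when $T,L\geq\ell_j$, and for $w_{\ell_j}$ times
the kernel of $\chi_j-\chi_{j+1}$. Together with \eqref{goal} this gives the three
conditions \eqref{adm}, with $b$ independent of $q$ once $g$ is small.

We use the following estimate. Let $\chi'$ be a bump centred at $k_*$, obtained from a
fixed bump by scaling, whose widths lie between $1/\ell_j$ and $1/\ell$. Then, for $i\leq j$,
\begin{equation}\label{taylor}
 \|\chi'\,(Q_i-Q_i(k_*))\|_j\lesssim\int\min(1,|\xi|/\ell)\,w_{\ell_j}(\xi)\,\d|Q_i|(\xi)
 \lesssim\frac{\ell_i}{\ell}\,\|Q_i\|_i .
\end{equation}
For the first inequality, remove the phase due to $k_*$ and compare the kernel of $\chi'$
with its translate by $\xi$. For the second, treat $|\xi|\leq\ell_j$ and $|\xi|>\ell_j$
separately. Note that $\sum_i\ell_i\|Q_i\|_i\lesssim q|g|^2$ by \eqref{Q}.

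If $m=0$, take $D_*=D$. Scaling gives $\|S\|_j\lesssim\ell_j$. By (S2), $Q_i(0)=0$, so
\eqref{taylor} with $\ell=\ell_j$ gives $\|K\|_j\lesssim q|g|^2/\ell_j$. If $m>0$ and
$(\zeta,\lambda)\in\cU_1$, take again $D_*=D$. Then $\|S\|_j\lesssim1$ and
$\|K\|_j\lesssim q|g|^2$. In both cases \eqref{goal} follows.

\subsection{The unstable leptons}
It remains to consider $m>0$ and $(\zeta,\lambda)\in\cU_2$. By symmetry it is enough to
treat the part of $\tilde\chi_j$ near $k_*=(m,0)$. Let $\Pi=\Pi^+(0)$. Let
$\Sigma_l^{(2)}$ be the coefficient of $g^2$ in $\Sigma_l$, computed with any fixed
$J\geq l$.

\begin{lemma}\label{second}
The limit $z$ in \eqref{za} exists. For $(\zeta,\lambda)=(i,\lambda_0)$,
\[
 \lim_{l\to\infty}\Pi\,\Sigma^{(2)}_l(k_*)\,\Pi=-iz\,\Pi .
\]
\end{lemma}

\begin{proof}
By (S1), $\Sigma^{(2)}_l$ comes from two vertices $U$ joined by three lines with covariance
$(1-\chi_l)D^{-1}$. Decompose each line into the slices $(\chi_i-\chi_{i+1})D^{-1}$, $i<l$.
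By the eigenvalue bounds, \eqref{damp} and scaling, slice $i$ has $L^1$ norm
$\lesssim\ell_i$ and supremum $\lesssim\ell_i^{-3/2}$. This holds uniformly on $\cU_1$, on
$\mathcal C\times\{\lambda_0\}$, and for $\lambda=\lambda_0$ and $\zeta$ near any given point of
$\mathcal C\setminus\{i\}$. Use the $L^1$ norm for the line of lowest index. Then
\[
 \|\Sigma^{(2)}_{l+1}-\Sigma^{(2)}_l\|_{L^1}\lesssim
 \sum_{i\leq i'\leq l}\ell_i\,\ell_{i'}^{-3/2}\ell_l^{-3/2}\lesssim\ell_l^{-3/2}.
\]
So $\Sigma^{(2)}_l(k_*)$ has a limit $\Sigma^{(2)}(k_*)$. It is holomorphic on $\cU_1$,
holomorphic in $\zeta$ along $\mathcal C\setminus\{i\}$, and continuous on $\mathcal C$.

For real $\zeta,\lambda$ and $p=0$, this limit is $\zeta^2$ times the Fourier transform of
the free time-ordered two-point function of $\mathsf j$ and $\mathsf j^*$ at imaginary time
$\zeta s$. By rotation invariance and the definition of $\gm$,
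\[
 \Pi\,\Sigma^{(2)}(k_*)\,\Pi=\zeta^2\int\frac{\gm(\d E)}{\zeta E-im}\;\Pi
 =-\zeta\int\frac{\gm(\d E)}{im/\zeta-E}\;\Pi .
\]
This identity extends analytically to $\lambda=\lambda_0$ and
$\zeta\in\mathcal C\setminus\{i\}$. Letting $\zeta\to i$ proves both assertions.
\end{proof}

We now choose the reference symbol
\begin{equation}\label{Dstar}
 D_*(k)=\e^{p^2/4}\Big(-ik_0+\zeta\big(\omega(\lambda_0p)+g^2z\big)
 (\Pi^+-\Pi^-)(\lambda_0p)\Big).
\end{equation}
Near $k_*$ its only small eigenvalue is, up to the Gaussian factor,
$d=-ik_0+\zeta(\omega(\lambda_0p)+g^2z)$. For $\zeta\in\mathcal C$ we have
$\Re(\zeta z)\geq\Gamma/2-|z||\zeta-i|$. So \eqref{damp} gives
$\Re d\gtrsim g^2+|\zeta-i|+p^2$ for small $g$. Moreover
$\Im d=m-k_0+O(g^2+|\zeta-i|+p^2)$. Hence
\begin{equation}\label{d}
 |d|\gtrsim g^2+|\zeta-i|+|k_0-m|+p^2 .
\end{equation}
We fix the constant $c$ in $\vartheta=cg^2$ so small that \eqref{d} persists on $\cU_2$.

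On the support of $\tilde\chi_j$ we have $|k_0-m|+p^2\gtrsim1/\ell_j$ if $j<J$, while
$g^2\geq1/\ell_J$. The derivatives of $d$ in the variables $\ell_j(k_0-m)$ and
$\ell_j^{1/2}p$ are $O(1/\ell_j)$. So, with $S_0=\tilde\chi_j/d$ and errors measured in
$\|\cdot\|_j$,
\[
 \|S_0\|_j\lesssim\min(\ell_j,|\zeta-i|^{-1}),\qquad S=S_0\Pi+O(\ell_j^{1/2}).
\]
This gives the first part of \eqref{goal}. From now on constants may depend on $q$. By
\eqref{taylor} with $\ell=\ell_j^{1/2}$,
\[
 K=\tilde\chi_jK_0+O(g^2\ell_j^{-1/2}),\qquad
 K_0=\zeta g^2z\,(2\Pi-1)+\Sigma_{j-1}(k_*)=O(g^2).
\]
Since $\ell_j\lesssim g^{-2}$, we obtain $\|K\|_j\lesssim1/\ell_j$ and
\begin{equation}\label{SKS}
 \|SKS\|_j\lesssim\ell_j\big(\|S_0\|_j\,|\Pi K_0\Pi|+|g|\big).
\end{equation}

We claim that $\|S_0\|_j|\Pi K_0\Pi|\to0$ as $g\to0$, uniformly in $j\leq J$ and $\zeta$.
Fix $l$. If $j\leq l$ or $|\zeta-i|\geq|g|$, this product is $O_l(|g|)$. Otherwise,
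\eqref{Q} gives $\Sigma_{j-1}(k_*)=\Sigma_l(k_*)+O(g^2\ell_l^{-5/4})$. The first $l$ steps of
the recursion are holomorphic in $(g,\zeta)$ in an $l$-dependent neighbourhood of $(0,i)$,
because $D$ is invertible on the supports of the slices involved. Therefore
\[
 g^{-2}|\Pi K_0\Pi|\leq\big|iz\Pi+\Pi\Sigma^{(2)}_l(k_*)\Pi\big|_{\zeta=i}
 +O(\ell_l^{-5/4})+O_l(|g|).
\]
As $\|S_0\|_j\lesssim g^{-2}$, the claim follows from Lemma~\ref{second} by letting first
$g\to0$ and then $l\to\infty$.

By \eqref{SKS}, $\|SKS\|_j=o(1)\ell_j$, and so $\|(SK)^2\|_j=o(1)$. Summing odd and even $n$
separately gives \eqref{goal}. Lemma~\ref{cov} is proved. \qed

We have also shown that, for a massive species and uniformly on $\cU_2$,
\begin{equation}\label{close}
 \sup_\xi w_{\ell_j}(\xi)\,\big|\big(C_j-(\chi_j-\chi_{j+1})D_*^{-1}\big)(\xi)\big|
 =o(1)\,\gamma_j^2,\qquad0\leq j\leq J .
\end{equation}
For $j=0$ this holds because $(1-\chi_1)(D^{-1}-D_*^{-1})$ and its derivatives are
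$O(g^2\e^{-p^2/8}(1+k_0^2)^{-1})$.

\section{Proof of Theorems~\ref{t2}, \ref{t3} and \ref{t4}}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $F(\tau)=F_{A^*,B}(\tau,0)$. By \eqref{ident}, $\Phi(\zeta,\lambda;s,0)=F(\zeta s)$ for real
$\lambda$, hence on all of $\cU_1$. By continuation in $\zeta$ the same is true on
$\cU_2\cap\{\Re\zeta>0\}$. For each $s>0$, $\Phi$ therefore continues $F$ to the disc
$|\tau-is|<3\vartheta s$. These continuations agree, because a nonempty intersection of two
such discs is connected and meets the right half-plane. So $F$ is holomorphic near the sector
$0\leq\arg\tau\leq\pi/2+\vartheta$, $\tau\neq0$, and $|F(\tau)|\leq C(1+|\tau|)^{-3}$ there by
\eqref{bound}. This gives $(iii)$ for $t>0$. Negative times follow by complex conjugation.

For $\Im z>0$,
\[
 (A\Omega,P_\perp(H-z)^{-1}B\Omega)=\int_0^{i\infty}\e^{z\tau}F(\tau)\,\d\tau ,
\]
which is bounded. Rotating the path to $\arg\tau=\pi/2+\vartheta$ gives a bounded
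continuation to $-\vartheta<\arg z<\pi-\vartheta$. This proves $(ii)$.

By $(ii)$, the spectral measure of $P_\perp A\Omega$ has a bounded density, which is real
analytic on $(0,\infty)$. These vectors are dense in $\Omega^\perp$, and a nonzero analytic
density has support $[0,\infty)$. This proves $(i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
The vacuum state is even, so we may assume that $A\in\cP$ has definite parity. Let $\gn$ be
the joint spectral measure of $P_\perp A\Omega$, and $F=F_{A^*,A}$. In this proof $k=(E,p)$,
$X=(t,x)$ and $X\cdot k=tE-x\cdot p$. Set
\[
 T_N(k,X)=\int\e^{-iNX\cdot k'-N|k'-k|^2}\,\gn(\d k').
\]
We use the standard description of the analytic wave front set (\cite{Sj},
\cite[Section~9.6]{Ho}). It says that $\gn$ is a real analytic function near $k$ if every ray
in $\R^4\setminus\{0\}$ contains a point $X$ such that $T_N$ decreases exponentially as
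$N\to\infty$, uniformly near $(k,X)$. We check this when $|p|<\kappa E$. The theorem then
follows because $\cP\Omega$ is dense.

Let $\delta=1-\kappa$ in case $(i)$ and $\delta=1$ in case $(ii)$. We take
$|g|\leq g_1(\delta/2)$. The Fourier transform of the Gaussian gives
\begin{equation}\label{FBI}
\begin{gathered}
 T_N(k,X)=\Big(\frac N{4\pi}\Big)^2\int_{\R^4}F(iNY_0,N\mathbf Y)\,\e^{N\varphi(Y)}\,\d Y,\\
 \varphi(Y)=i(Y-X)\cdot k-\tfrac14(Y-X)^2,
\end{gathered}
\end{equation}
where $Y=(Y_0,\mathbf Y)$ and the square is the Euclidean bilinear one.

Suppose first that $|x|>(1+\delta)|t|$. The function $F(iY_0,\mathbf Y)$ differs from
$\la[\alpha_Y(A^*),A]_\mp\ra$ by the Fourier transform of a finite measure supported in
$E\leq0$. That measure contributes $O(\e^{-NE^2})$ to $T_N$. The commutator is bounded, and by
\eqref{LR} its value at $NY$ is exponentially small for $Y$ near $X$. So $T_N$ is exponentially
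small.

Suppose now that $|x|\leq(1+\delta)|t|$. By complex conjugation we may assume $t>0$. The region
$Y_0\leq0$ in \eqref{FBI} then contributes an exponentially small term. For
$(\zeta,\lambda)\in\cU$ with $|\arg\zeta-\pi/2|<\pi/4$, consider
\[
 \mathcal I(\zeta,\lambda)=-i\zeta\lambda^{-3}\int_0^\infty\!\d s\int_{\R^3}\!\d y\;
 \Phi(\zeta,\lambda;Ns,Ny)\,\e^{N\varphi(-i\zeta s,\,y/\lambda)} .
\]
This function is holomorphic. On $\cU_1\cap\{\lambda\in\R\}$ it equals the integral in
\eqref{FBI} over $Y_0>0$, by \eqref{ident} and Cauchy's theorem in $Y_0$. It is therefore
constant. We evaluate it at a point $(\zeta,\lambda)=(i\e^{i\theta},\e^{-i\theta'})$. Maximizing
the quadratic polynomial $\Re\varphi(\e^{i\theta}s,\e^{i\theta'}y)$ over $(s,y)\in\R^4$, we find
$|\mathcal I|\leq C\e^{N\mathcal M}$ for $N\geq1$, with
\begin{align*}
 \mathcal M={}&-\frac{\tan2\theta}2\,tE+\frac{\tan2\theta'}2\,x\cdot p\\
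 &+\frac{\sin^2\theta}{\cos2\theta}\Big(\frac{t^2}4+E^2\Big)
 +\frac{\sin^2\theta'}{\cos2\theta'}\Big(\frac{x^2}4+p^2\Big).
\end{align*}
It remains to make $\mathcal M$ negative; this is an open condition on $(k,X)$. As $\mathcal M$ is
homogeneous in $(k,X)$ and we may choose the length of $X$, we can assume $E=1$.

In case $(i)$ choose $t=1$ and $\theta=\theta'-\theta'^2$. Since
$x\cdot p\leq(1+\delta)\kappa=1-\delta^2$, we have
$\mathcal M\leq-\delta^2\theta'+O(\theta'^2)$. This is negative for a small $\theta'>0$ depending
only on $\kappa$. The corresponding point lies in $\cU_3(\theta'^2/2)$, and this determines
$g_\kappa$.

In case $(ii)$ choose $\theta=\vartheta$, $\theta'=1/20$ and $t=2\vartheta$. The corresponding
point lies in $\cU_2$. Since $|x|\leq4\vartheta$ and $|p|\leq\vartheta$,
\[
 \mathcal M\leq\vartheta^2\big(-2+0.21+1+0.02+O(\vartheta^2)\big)<0 .\qedhere
\]
\end{proof}

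\begin{proof}[Proof of Theorem~\ref{t4}]
Take $A=\psi(f)$, $B=\psi^*(f)$, $(\zeta,\lambda)=(i,\lambda_0)$ and $\xi=(t,0)$. By the proof of
Theorem~\ref{t2}, the interacting amplitude equals $\Phi(i,\lambda_0;\xi)$. The vertices $A_0$ and
$B_0$ are linear. By \eqref{eps}, \eqref{obs} and Lemma~\ref{tree},
\[
 \big\|Y_j^\xi-\E_{C_j}(A_0^{[\xi]}B_0)\big\|_{\rho_j/2}\lesssim|g|\,\gamma_j^2/w_{\ell_j}(\xi).
\]
The subtracted term is a constant, so later steps do not change it. It vanishes for $j>J$. We sum
over $j$, using \eqref{close} and
$\sum_j\gamma_j^2/w_{\ell_j}(\xi)\lesssim(1+t)^{-3/2}$. This gives
\[
 \Phi(i,\lambda_0;\xi)=\E_{D_*^{-1}}(A_0^{[\xi]}B_0)+o(1)(1+t)^{-3/2},
\]
uniformly in $t>0$. Since $\Im(\omega(\lambda_0p)+g^2z)<0$, the inverse Fourier transform of
$D_*^{-1}$ in $k_0$ is, for $t>0$,
\[
 \e^{-ig^2zt}\,\e^{-p^2/4}\,\e^{-it\omega(\lambda_0p)}\,\Pi^+(\lambda_0p).
\]
Replace $\lambda_0$ by $\lambda$ here and in $A_0,B_0$. The resulting integral over $p$ is
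holomorphic for $|\lambda-1|<1/10$. For real $\lambda$ it equals
$\e^{-ig^2zt}(f,\e^{-it\omega}\Pi^+f)$, so it has this value at $\lambda_0$ too.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{tree}}

We use the tree formula of Brydges, Battle and Federbush, in the form
\cite[Theorem~3]{SW}. Give each of the polynomials $V_0,\dots,V_n$ its own copy of the fields. Let
$\Delta_{rr'}$ be the operator which contracts a $\Psi$ of copy $r$ with a $\bar\Psi$ of copy $r'$
by means of $C^\per$. Then
\begin{equation}\label{BBF}
 \E_C^T(V_0;\dots;V_n)=\sum_{\mathcal T}\int\d P_{\mathcal T}(M)\;
 \e^{\sum M_{rr'}\Delta_{rr'}}\prod_{\{r,r'\}\in\mathcal T}(\Delta_{rr'}+\Delta_{r'r})\prod_rV_r ,
\end{equation}
the copies being identified at the end. The sum runs over the trees on $\{0,\dots,n\}$. Each
$P_{\mathcal T}$ is a probability measure, independent of $C$, on positive semidefinite matrices
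with unit diagonal. Odd polynomials are reduced to even ones by multiplying them by auxiliary
Grassmann generators.

Take $V_0=W$ and $V_r=I(R)$ for $r\geq1$. Starting from the leaves of the tree, combine the
integral over $\R^4/\mathbb L$ in each $I(R)$ with the sum over $\mathbb L$ in the tree line leading
towards the root. This gives an integral over $\R^4$, with $C$ in place of $C^\per$ on that line.
The signs cancel, because the remaining factor is antiperiodic under translation of the subtree.
The resulting expression defines $\cE_n(W;R)$, also for $T=L=\infty$. With the two fixed vertices
$W^{[\xi]}$ and $W'$, the same procedure, rooted at $W'$, leaves one sum over $\mathbb L$. This sum
translates $W^{[\xi]}$, and its term $\mathbf n=0$ defines $\cE_n^\xi(W,W';R)$. This proves $(i)$.

The exponential in \eqref{BBF} produces determinants of the type in \eqref{adm}, since $M$ is the
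Gram matrix of a family of unit vectors. A field which is not on a tree line therefore costs
$\rho/4$ if it is contracted and $\rho/2$ if it is not. A monomial of degree $N$ with $d$ tree lines
contributes at most
\[
 N(N-1)\cdots(N-d+1)\,(3\rho/4)^{N-d}\leq d!\,(4/\rho)^d\rho^N .
\]
For $n\geq1$, Cayley's formula shows that the incidence numbers $d_r$ satisfy
\[
 \sum_{\mathcal T}\prod_rd_r!=(n-1)!\sum_{d_0+\dots+d_n=2n}\ \prod_rd_r\leq8^nn! .
\]

Call the radius of a monomial the largest distance of its fields from its origin. Every field lies
within a distance from the origin of $W$ bounded by the sum of the radius of $W$, twice the other
radii, and the lengths of the tree lines. The weight is submultiplicative, and
$w_\ell(2\xi)\leq2^5w_\ell(\xi)$. Integrating from the leaves, each tree line gives a factor
$b\ell$. Altogether we obtain the factor
$n!\,(8\cdot16\cdot2^5\,b\ell\rho^{-2}\|R\|_{\rho,\ell})^n=n!\,\varepsilon^n$. This proves the first
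bound in $(ii)$, and the second is the same without the weight.

With two fixed vertices there are $n+1$ tree lines, and $|\xi|$ is bounded by the analogous sum of
radii and lengths. Estimate one line on the path between the two fixed vertices by
$\sup w_\ell|C|\leq\rho^2$. Removing it leaves two rooted trees, which are integrated as before.
This gives the third bound.

Formula \eqref{BBF} is covariant under every linear substitution of the fields which preserves $C$
and $\mathbb L$. The other statements in $(iii)$ follow from the bounds above and dominated
convergence. \qed

\end{document}
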